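\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\nn}{\mathsf{n}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sh}{sh}

\begin{document}

\title[The exponent $5/6$ in a shifted convolution problem]{The exponent $5/6$ for the shifted convolution of ${\rm GL}(3)$ coefficients with the divisor function}
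\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the smooth shifted convolution sum of length $x$ of the Fourier coefficients of a cusp form for ${\rm SL}_3(\Z)$ with the divisor function by $x^{5/6+\eps}$, for all shifts up to $x^{2/3}$. The previous exponents were $41/42$ (Blomer and Li) and $21/22$ (Hu and L\"u). The bound follows from square-root cancellation in mean square over these shifts, which we prove by iterating a reciprocity formula for a period integral. For all shifts up to $x^{1-\eps}$ we obtain the exponent $17/18$. As an application, the saving in the first moment of Dirichlet twists of a ${\rm GL}(3)$ $L$-function increases from $1/41$ to $1/5$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Shifted convolution problems}
There are four shifted convolution problems of type ${\rm GL}(3)\times{\rm GL}(2)$, since each factor may be a divisor function or come from a cusp form. The two that involve the ternary divisor function,
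$$\sum_{n\leq x}\tau_3(n)\tau(n+1)\quad\text{and}\quad\sum_{n\leq x}\tau_3(n)\lambda(n+1),$$
are the best understood. After work of Hooley \cite{Ho}, Deshouillers \cite{De} and Pitt \cite{Pi}, their smooth versions were evaluated with error $O(x^{5/6+\theta/3+\eps})$, $\theta=7/64$, by Topacogullari \cite{To} and Tang \cite{Ta}. These results depend on opening $\tau_3$ as a convolution.

Much less is known when $\tau_3(n)$ is replaced with the Hecke eigenvalues $A(n,1)$ of a Hecke--Maass cusp form $F$ for ${\rm SL}_3(\Z)$. If the second factor is also cuspidal, Munshi \cite{Mu} obtained a power saving and Xi \cite{Xi} reached the exponent $21/22$. This paper concerns the fourth case,
$$S(h)=\sum_{\lambda_1m-\lambda_2n=h}A(n,1)\tau(m)W_0\Big(\frac{|\lambda_1|m}{x}\Big)W\Big(\frac{|\lambda_2|n}{x}\Big),$$
where $\lambda_1,\lambda_2$ are non-zero integers and $W,W_0$ are smooth functions supported in $[1,2]$. Blomer and Li \cite[Theorem 1]{BL} proved $S(h)\ll x^{41/42+\eps}$ uniformly in $h,\lambda_1,\lambda_2$ by combining two circle methods. Hu and L\"u \cite{HL} refined their argument and obtained $S(h)\ll x^{21/22+\eps}$ for $\lambda_1=\lambda_2=1$ and $1\leq h\leq x$.

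We obtain, unconditionally, the exponent that \cite{To} gives for $\tau_3$ when $\theta=0$.

\begin{theorem}\label{thm1}
Let $\lambda_1,\lambda_2\in\Z\setminus\{0\}$, $x,H\geq1$ and $\eps>0$. Then
$$\sum_{|h|\leq H}|S(h)|^2\ll_{F,W,W_0,\eps}x^{1+\eps}\big(|\lambda_1^2\lambda_2|H+|\lambda_1||\lambda_2|^{1/3}x^{2/3}\big).$$
In particular, for fixed $\lambda_1,\lambda_2$ and uniformly in $|h|\leq x^{2/3}$ we have
$$S(h)\ll x^{5/6+\eps}.$$
\end{theorem}

For larger shifts Theorem \ref{thm1} gives $S(h)\ll x^{1/2+\eps}|h|^{1/2}$. Beyond $x^{4/5}$ the following bound is stronger.

\begin{theorem}\label{thm2}
Fix $\lambda_1,\lambda_2$ and $\eps>0$. For $x^{4/5}\leq|h|\leq x^{1-\eps}$ we have $S(h)\ll x^{13/18+\eps}|h|^{2/9}$. Hence $S(h)\ll x^{17/18+\eps}$ uniformly in $|h|\leq x^{1-\eps}$.
\end{theorem}

The proofs also cover the variation in \cite[Theorem 2]{BL}: both theorems hold, uniformly in $A_1A_2\asymp x/|\lambda_1|$, if $\tau(m)W_0(|\lambda_1|m/x)$ is replaced with $\sum_{ab=m}v_1(a/A_1)v_2(b/A_2)$ for smooth $v_1,v_2$ supported in $[1,2]$.

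One can trade part of the saving for uniformity in the coefficients. For coprime $\lambda_1,\lambda_2$ the Cauchy--Schwarz inequality gives $S(h)\ll x^{1+\eps}|\lambda_1|^{-1/2}|\lambda_2|^{-1}+x^{1/2+\eps}$. Using this when $|\lambda_1|^{1/2}|\lambda_2|\geq x^{1/12}$ and Theorem \ref{thm1} otherwise, we get $S(h)\ll x^{11/12+\eps}$ uniformly in all $\lambda_1,\lambda_2$ and $|h|\leq x^{1/2}$.

The expected bound $x^{1/2+\eps}$ for an individual shift remains open. We also do not improve on \cite{HL} for shifts of size $x^{1-o(1)}$.

\medskip

The proofs of Theorems \ref{thm1} and \ref{thm2} use no circle method and no bounds for character sums. We first enlarge the mean square of $S(h)$ by further non-negative terms. Let $\cB(X,T)$ be the Fourier transform in $h$, at frequencies of size $T/X$, of the resulting density for sums of length $X$, normalized so that the trivial bound is $1$. It can be written as an integral over ${\rm SL}_3(\Z)\backslash{\rm SL}_3(\R)$ of two cusp forms against a sum over integral $2\times3$ matrices. Poisson summation over these matrices gives a relation of the rough shape
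$$\cB(X,T)\approx\frac{T^3}{X}\,\cB\Big(\frac{T^6}{X},T\Big).$$
The trivial bound on the right yields square-root cancellation in mean square for $H\geq x^{3/4}$. By positivity, this improves the bound on the right. Repeating the argument produces the exponents $3/4,7/10,15/22,\ldots$, which tend to $2/3$.

Several ingredients have precedents. Realizing weight functions by smooth vectors goes back to Venkatesh \cite{Ve} and, for shifted convolution sums, to Blomer and Harcos \cite{BH}. Bounding a period by the mean square of a short unipotent average is also an idea from \cite{Ve}. The unfolding in Lemma \ref{poisson} is that of Siegel \cite{Si}, and Poisson summation over rectangular matrices is the classical route to functional equations of Eisenstein series \cite{Ko}. Iterations based on a reciprocity and positivity occur in \cite{DI,HB}.

\subsection{An application}
Blomer and Li \cite[Theorem 3]{BL} used their bound to prove the following formula with error term $O(Q^{2-1/41+\eps})$.

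\begin{theorem}\label{thm3}
Let $W$ be smooth and supported in $[1,2]$, with Mellin transform $\widetilde W$. For $Q\geq1$ and $\eps>0$ we have
$$\sum_qW\Big(\frac qQ\Big)\sum_{\substack{\chi\ ({\rm mod}\ q)\\ \chi\ {\rm primitive,\ even}}}L(1/2,F\times\chi)=\frac{\widetilde W(2)}{2\zeta(2)^2}Q^2+O_{F,W,\eps}(Q^{2-1/5+\eps}).$$
\end{theorem}

\section{Preparation}

The letters $\eps$ and $B$ denote a small and a large positive constant, not necessarily the same at each occurrence. Implied constants may depend on them and on $F$.

\subsection{Automorphic forms}
Put $G={\rm SL}_3(\R)$, $\Gamma={\rm SL}_3(\Z)$, $G_2={\rm SL}_2(\R)$, $\Gamma_2={\rm SL}_2(\Z)$. Let $\mathcal M_k$ be the set of integral $2\times2$ matrices of determinant $k$. For $s\in{\rm GL}_2(\R)$, a row $\bp\in\R^2$ and a column $\bc\in\R^2$ we write
$$\iota(s)=\begin{pmatrix}\det s^{-1}&\\&s\end{pmatrix},\quad u(\bp)=\begin{pmatrix}1&\bp\\&I_2\end{pmatrix},\quad\bar u(\bc)=\begin{pmatrix}1&\\\bc&I_2\end{pmatrix},\quad\nn(\theta)=\begin{pmatrix}1&\theta\\&1\end{pmatrix}.$$
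For scalars we abbreviate $\iota(t)=\iota(tI_2)$ and $u_p=u((p,0))$. Let $N_2=\nn(\R)$. We equip $N_2\backslash G_2$ with Lebesgue measure in the bottom row, and $G_2$ with the product of this measure and $d\theta$.

Let $\pi$ be the space of smooth vectors in the subrepresentation of $L^2(\Gamma\backslash G)$ generated by $F$. We extend its elements to ${\rm GL}_3(\R)=\R^\times\times G$, trivially on scalars. We write $\cS(\varphi)$ for the sum of the sup-norms of the derivatives of $\varphi\in\pi$ up to some order $B$, so that $\cS(g\varphi)\ll(\|g\|\|g^{-1}\|)^B\cS(\varphi)$. For a Schwartz function, $\cS$ denotes a Schwartz norm. Let $\mathcal W_\varphi$ be the Whittaker function of $\varphi$, put $A(-n,m)=A(n,m)$, and let $\sh(\cdot)$ be the length of a shortest non-zero vector in a lattice.

We use four standard facts:
\begin{gather}
\varphi(g)\ll\cS(\varphi)\sh(\Z^3g)^B,\label{decay}\\
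\varphi^{(m)}(g):=\int_{[0,1]^2}\varphi(u(\bp)g)e(-mp_1)\,d\bp=\sum_{n\neq0}\frac{A(n,m)}{m|n|}\mathcal W_\varphi(\diag(mn,n,1)g),\label{fourier}\\
\sum_{m^2|n|\leq N}|A(n,m)|^2\ll N,\label{RS}\\
\mathcal W_\varphi(\diag(y_1y_2,y_1,1))\ll\cS(\varphi)|y_1y_2|^{1/2}(1+|y_1|+|y_2|)^{-B}.\label{whit}
\end{gather}
Here $m\geq1$. For \eqref{decay} see \cite{MS}, and for the Fourier expansion and the Rankin--Selberg bound see \cite{Go}. The bound \eqref{whit} is the estimate for Whittaker functions in terms of their leading exponents \cite[\S15.2]{Wa}. These exponents are $y_1^{1-\alpha_i}y_2^{1+\alpha_j}$, and the Langlands parameters satisfy $|\Re\alpha_j|<1/2$ by \cite{JS}.

For $y\neq0$ and $s\in G_2$ put
$$K_\varphi(y,s)=|y|^{-1}\mathcal W_\varphi(\diag(y,y,1)\iota(s)).$$
Then
\begin{equation}\label{equiv}
K_\varphi(y,\nn(\theta)s)=e(y\theta)K_\varphi(y,s),\qquad K_{u_p\varphi}(y,s)=e(ps_{22})K_\varphi(y,s).
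\end{equation}

\begin{lemma}\label{kirillov}
For every $w\in C_c^\infty(\R^\times)$ there is $\varphi\in\pi$ with $K_\varphi(y,I_2)=w(y)$.
\end{lemma}

\begin{proof}
Given $y_0\neq0$, some translate $\varphi$ of $F$ has $K_\varphi(y,I_2)\neq0$ near $y_0$. By \eqref{equiv}, integrating $\iota(\nn(\theta))\varphi$ against a Schwartz function of $\theta$ multiplies $K_\varphi(y,I_2)$ by an arbitrary Schwartz function of $y$. Now use a partition of unity.
\end{proof}

\subsection{A completed mean square}
A \emph{line} $\fl$ consists of three positive integers $m,d_1,d_2$ and a coset of $\Z(d_2,d_1)$ in $\Z^2$. We attach to it the numbers
$$\kappa=md_1^2d_2,\qquad\nu=m^2d_1^3d_2^3,\qquad\omega_\fl=m^2d_1^4d_2^3$$
and the shift
$$h_\fl=\kappa^2j-\nu n=m^2d_1^3d_2^2(d_1j-d_2n),$$
where $(j,n)$ is any point of the coset. For a function $w$ on $\R^2\times\R^\times$ and an interval $I$ define
$$\Sigma_\fl(w)=\sum_{\substack{q,r,n\in\Z,\ n\neq0\\(qr,n)\in\fl}}A(n,m)w(\kappa q,\kappa r,\nu n),\qquad\|w\|_I^2=\sum_{h_\fl\in I}\omega_\fl|\Sigma_\fl(w)|^2.$$
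We write $\|w\|_H=\|w\|_{[-H,H]}$ and $w_{Q,R,X}(q,r,n)=w(q/Q,r/R,n/X)$.

For $2/3\leq\sigma\leq1$ let $\cH(\sigma)$ be the statement that
\begin{equation}\label{hyp}
\|w_{Q,R,X}\|_H^2\ll_{w,\eps}(QRX)^\eps X(H+X^\sigma)
\end{equation}
for every $w\in C_c^\infty((\R^\times)^3)$, every $\eps>0$ and all $Q,R,X,H>0$. The left-hand side vanishes unless $Q,R,X\gg1$. The dual form has coefficients $\overline{A(n,m)}$, so $\cH(\sigma)$ holds for $F$ if and only if it holds for the dual form. Our main estimate is the following.

\begin{proposition}\label{main}
$\cH(2/3)$ is true.
\end{proposition}

\begin{remark}\label{ubp}
It suffices to prove \eqref{hyp} for each fixed product $w=w_1(q,r)w_2(n)$. Indeed, for fixed supports the uniform boundedness principle then bounds the implied constant by $\cS(w_1)^2\cS(w_2)^2$. Expanding a general $w$ in a Fourier series gives \eqref{hyp} with constant $O(\cS(w)^2)$. The same expansion shows that $w$ may depend on $\fl$, provided that its support stays in a fixed compact set and its derivatives are uniformly bounded. These comments apply equally to the other bounds for $\|w_{Q,R,X}\|_I$ below.
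\end{remark}

\subsection{A period integral}
For a real $2\times3$ matrix $Z$ of rank two, let $g_Z\in G$ have bottom rows $Z$. It is unique up to left multiplication by $u(\R^2)$. For $\varphi_1,\varphi_2\in\pi$ and $a\in G_2$ put
\begin{equation}\label{Psi}
\begin{gathered}
\Psi(g)=\varphi_1(g)\overline{\varphi_2(g\iota(a))},\\
\Psi^\flat(Z)=\sum_{d\geq1}\frac1{d^3}\sum_{D\in\mathcal M_d/\Gamma_2}\int_{[0,1]^2}\Psi(u(\bp)g_{D^{-1}Z})\,d\bp.
\end{gathered}
\end{equation}
The function $\Psi^\flat$ is left invariant under ${\rm GL}_2(\Z)$. Each lattice $\Z^3u(\bp)g_{D^{-1}Z}$ contains $\Z^2Z$, so
\begin{equation}\label{flatbound}
\Psi^\flat(Z)\ll\|\varphi_2\|_\infty\min\big(\|\varphi_1\|_\infty,\ \cS(\varphi_1)\sh(\Z^2Z)^B\big).
\end{equation}
We write $2\times3$ matrices as $(\mathbf z,Z')$, with a column $\mathbf z$ and a square matrix $Z'$. For a Schwartz function $\psi$ on $\R^2$ and $s\in G_2$ put
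$$E_\psi(s)=\sum_{v\in\Z^2}\psi(vs),\qquad\tilde\psi_s(q,r)=\int_\R\psi((q,z)s)e(rz)\,dz,\qquad\tilde\psi=\tilde\psi_{I_2}.$$
Given $X>0$, we attach to a pair $(\varphi,\psi)$ the weights
\begin{equation}\label{ws}
w^s(q,r,n)=\tilde\psi_s\Big(\frac q{\sqrt X},\frac r{\sqrt X}\Big)K_\varphi\Big(\frac nX,s\Big).
\end{equation}
By \eqref{equiv} and $\tilde\psi_{\nn(\theta)s}(q,r)=e(-qr\theta)\tilde\psi_s(q,r)$ we have
\begin{equation}\label{phase}
\Sigma_\fl(w^{\nn(\theta)s})=e(-\theta h_\fl/X)\Sigma_\fl(w^s).
\end{equation}

\begin{lemma}\label{period}
Let $X=\rho^6$, let $\Psi$ be as in \eqref{Psi}, and let $w_i^s$ be attached to $(\varphi_i,\psi_i)$. Then
$$\int_{\Gamma_2\backslash G_2}\Psi^\flat(0,\rho s)E_{\psi_1}(s)\overline{E_{\psi_2}(sa)}\,ds=\frac1{X^2}\sum_\fl\omega_\fl\int_{N_2\backslash G_2}\Sigma_\fl(w_1^s)\overline{\Sigma_\fl(w_2^{sa})}\,ds,$$
and both sides converge absolutely.
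\end{lemma}

\begin{proof}
The left-hand side converges by \eqref{flatbound}. Write $\cE(s)=E_{\psi_1}(s)\overline{E_{\psi_2}(sa)}$. The sum over $D$ in \eqref{Psi} is a Hecke operator, which we move onto $\cE$ by self-adjointness. By Parseval's identity and cuspidality,
$$\int_{[0,1]^2}\Psi(u(\bp)g)\,d\bp=\sum_{m\geq1}\sum_{\gamma\in\nn(\Z)\backslash\Gamma_2}\varphi_1^{(m)}(\iota(\gamma)g)\overline{\varphi_2^{(m)}(\iota(\gamma)g\iota(a))}.$$
After unfolding the sum over $\gamma$, the left-hand side becomes
$$\sum_{m,d_1,d_2}\frac1{d^3}\int_{\nn(\Z)\backslash G_2}\varphi_1^{(m)}\Big(\iota\Big(\frac{\rho s}{\sqrt d}\Big)\Big)\overline{\varphi_2^{(m)}\Big(\iota\Big(\frac{\rho sa}{\sqrt d}\Big)\Big)}\sum_{b\ ({\rm mod}\ d_2)}\cE\Big(\frac1{\sqrt d}\begin{pmatrix}d_1&b\\&d_2\end{pmatrix}s\Big)ds,$$
where $d=d_1d_2$.

We replace $s$ with $\nn(\theta)\diag(t,1/t)s$, where $0\leq\theta\leq1$, $t=(\nu/X)^{1/2}$, and the new $s$ runs over $N_2\backslash G_2$. The Jacobian is $X/\nu$. By \eqref{fourier} and Poisson summation, the factors $\varphi_1^{(m)}$ and $E_{\psi_1}$ become
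$$\frac\nu{mX}\sum_nA(n,m)K_{\varphi_1}\Big(\frac{\nu n}X,s\Big)e(n\theta),\qquad\frac\kappa{\sqrt X}\sum_{q,r}\tilde\psi_{1,s}\Big(\frac{\kappa q}{\sqrt X},\frac{\kappa r}{\sqrt X}\Big)e\Big(-qr\frac{d_1\theta+b}{d_2}\Big).$$
The other two factors have the same form with $sa$ in place of $s$. Summing over $b$ and integrating over $\theta$ gives $d_2$ if the two points $(qr,n)$ differ by an element of $\Z(d_2,d_1)$, and $0$ otherwise. The total weight is
$$\frac1{d^3}\cdot\frac X\nu\cdot\frac{\nu^2}{m^2X^2}\cdot\frac{\kappa^2}X\cdot d_2=\frac{\omega_\fl}{X^2}.$$
If $a=I_2$ and the two pairs coincide, all terms of the resulting sum are non-negative. Absolute convergence in general follows from the Cauchy--Schwarz inequality.
\end{proof}

For $\beta>0$ we write $\psi^\beta(v)=\beta^{-1/2}\psi(\beta^{-1/2}v)$. Passing from $\psi$ to $\psi^\beta$ replaces $\tilde\psi_s(q,r)$ with $\tilde\psi_s(\beta^{-1/2}q,\beta^{1/2}r)$.

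\begin{lemma}\label{trivial}
For $w\in C_c^\infty((\R^\times)^3)$ we have $\|w_{Q,R,X}\|_\R^2\ll_w(QRX)^\eps X(X+QR)$. Consequently $\cH(1)$ holds, and for any $\sigma$ it suffices to verify \eqref{hyp} when $QR=X$ and $H\leq X$.
\end{lemma}

\begin{proof}
Suppose that $\psi(0)=\int\psi=0$. Then
\begin{equation}\label{Ebound}
E_{\psi^\beta}(s)\ll_\psi\sh(\Z^2s)^{-1}
\end{equation}
uniformly in $\beta$. For $\beta\leq1$ this holds because $\Z^2s$ has $O(r/\sh(\Z^2s)+r^2)$ non-zero points of length at most $r$. Poisson summation reduces the case $\beta>1$ to this one.

Let $w=w_1(q,r)w_2(n)$. Choose $\psi$ with $\tilde\psi=w_1$, so that $\psi(0)=\int\psi=0$, and choose $\varphi$ with $K_\varphi(\cdot,I_2)=w_2$. Put $\beta=Q/R$, $\eta=(QR/X)^{1/2}$ and $\mathsf d=\diag(1/\eta,\eta)$. The weight $w^s$ attached to $\varphi$ and $v\mapsto\eta\psi^\beta(v\mathsf d)$ equals $w_{Q,R,X}$ at $s=I_2$.

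Let $\lambda=\min(1,\eta^2)$, $\mathsf H=\diag(1,-1)$ and $\mathsf Y=\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$. The Sobolev inequality in the coordinates $\diag(1/y,y)\exp(\theta\lambda\mathsf Y)$, $(y,\theta)\in[1,2]\times[0,1]$, gives
$$|\Sigma_\fl(w_{Q,R,X})|^2\ll\frac1\lambda\sum_{\mathsf D}\int_{N_2\backslash G_2}|\mathsf D\,\Sigma_\fl(w^s)|^2\,ds,$$
where $\mathsf D$ runs over products of at most two of the operators $\mathsf H$, $\lambda\mathsf Y$. These operators act on the pair by the Leibniz rule. They replace $\psi$ with $\mathsf H\psi$ and $\lambda\eta^{-2}\mathsf Y\psi$, which again vanish at $0$ and have integral $0$. Now Lemma \ref{period} with $a=I_2$, \eqref{flatbound} and \eqref{Ebound} give
$$\|w_{Q,R,X}\|_\R^2\ll\frac{X^2\eta^2}\lambda\int_{\Gamma_2\backslash G_2}\frac{\min(1,\rho\sh(\Z^2s))}{\sh(\Z^2s\mathsf d)^2}\,ds\ll X(X+QR)(QRX)^\eps.$$
Here we used that $\sh(\Z^2s)\leq(\eta+1/\eta)\sh(\Z^2s\mathsf d)$, and that the set where $\sh(\Z^2s\mathsf d)\leq r$ has measure $O(r^2)$.

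If $QR/X$ is sufficiently large or sufficiently small, only lines with $|h_\fl|\asymp X+QR$ contribute, and \eqref{hyp} follows for every $\sigma$. The case $QR\asymp X$ reduces to $QR=X$ by Remark \ref{ubp}. The remaining claims are now clear.
\end{proof}

\subsection{Poisson summation over matrices}
On $\R^3$ we use the pairing $[v,v']=v_0v_0'+v_1v_2'-v_2v_1'$. For a Schwartz function $f$ on $M_{2\times3}(\R)$, let $\hat f$ be its Fourier transform for this pairing in each row. Define $g^\vee$ by $[vg,v'g^\vee]=[v,v']$. The map $g\mapsto g^\vee$ is the inverse transpose followed by conjugation by an element of $\Gamma\cap{\rm SO}(3)$, and it fixes $\iota(G_2)$ pointwise. Put $\varphi^\vee(g^\vee)=\varphi(g)$. Then $\varphi^\vee$ is a smooth vector for the dual form, and $\Psi^\vee$ is given by \eqref{Psi} with $\varphi_1^\vee,\varphi_2^\vee$ and the same $a$.

Let $\mathfrak X$ be the quotient of the real $2\times3$ matrices of rank two by the left action of ${\rm GL}_2(\Z)$, with Lebesgue measure. To a finite family $\mathbf f=(f_k)_{k\geq1}$ of Schwartz functions we attach
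\begin{gather*}
\cF(Z)=\sum_{\substack{M\in M_2(\Z)\\\det M\neq0}}f_{|\det M|}(MZ),\\
\mathcal R(\Psi,\mathbf f)=\int_{\Gamma\backslash G}\Psi(g)\sum_k\sum_{M\in\mathcal M_k/\Gamma_2}\sum_{\substack{Z\in M_{2\times3}(\Z)\\{\rm rank}\,Z\leq1}}f_k(MZg)\,dg.
\end{gather*}
Here $dg=d\bp\,dZ$ for $g=u(\bp)g_Z$. Let $\mathbf f^*$ be the family $f_k^*(Z)=k^{-3}\hat f_k(Z/k)$, and let $\cF^*$ be attached to it.

\begin{lemma}\label{poisson}
We have $\|\cF\|_{L^2(\mathfrak X)}=\|\cF^*\|_{L^2(\mathfrak X)}$ and
$$\int_{\mathfrak X}\Psi^\flat\cF+\mathcal R(\Psi,\mathbf f)=\int_{\mathfrak X}(\Psi^\vee)^\flat\cF^*+\mathcal R(\Psi^\vee,\mathbf f^*).$$
\end{lemma}

\begin{proof}
Fix representatives for $\mathcal M_k/\Gamma_2$ and put $f(Z)=\sum_k\sum_Mf_k(MZ)$. Then $\cF(Z)=\sum_{\gamma\in{\rm GL}_2(\Z)}f(\gamma Z)$. The matrices $M'=kM^{-\top}$ also represent $\mathcal M_k/\Gamma_2$, and $\hat f(Z)=\sum_k\sum_{M'}f_k^*(M'Z)$.

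We have $\|\cF\|^2=\sum_\gamma\langle f(\gamma\,\cdot),f\rangle$, and the series converges absolutely since its terms are $O(\|\gamma\|^{-3})$. The first claim follows from Plancherel's theorem.

For the second claim we integrate the Poisson formula $\sum_Zf(Zg)=\sum_Z\hat f(Zg^\vee)$ against $\Psi(g)$, which is justified by \eqref{decay}. An integral matrix of rank two is uniquely $DZ_0$, where $D$ is one of the representatives of some $\mathcal M_d/\Gamma_2$ and $Z_0$ consists of the bottom rows of an element of $u(\Z^2)\backslash\Gamma$. Hence the terms of rank two on the left unfold to $\int\Psi^\flat(Z)f(Z)\,dZ=\int_{\mathfrak X}\Psi^\flat\cF$. The right-hand side unfolds in the same way.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

Let $T\geq2$ and $\beta>0$. For a real $2\times2$ matrix $M$ with rows $v,v'$ put
$$\langle M\rangle=\beta^{-1/2}(v,v'\nn(T))\in\R^4.$$
We denote points of $\R^4$ by $\bx=(q,z,q',z')$. For a Schwartz function $\phi$ on $\R^4$, and $\Psi$ as in \eqref{Psi} with $a=\nn(T)$, define
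$$\cE_\phi(s)=\frac1\beta\sum_{M\in M_2(\Z)}\phi(\langle Ms\rangle),\qquad C_X(\varphi_1,\varphi_2;\phi)=\int_{\Gamma_2\backslash G_2}\Psi^\flat(0,X^{1/6}s)\cE_\phi(s)\,ds.$$
If $\phi=\psi_1\otimes\overline{\psi_2}$, this is the period in Lemma \ref{period} for $\psi_1^\beta,\psi_2^\beta$. If $X^{\pm1},\beta^{\pm1},T\leq L$, then \eqref{flatbound} gives the crude bound
\begin{equation}\label{crude}
C_X(\varphi_1,\varphi_2;\phi)\ll L^{O(1)}\cS(\varphi_1)\cS(\varphi_2)\sup_\bx(1+|\bx|)^5|\phi(\bx)|.
\end{equation}
Directly from the definition, for $t>0$,
\begin{equation}\label{scale}
C_X(\varphi_1,\varphi_2;\phi)=C_{t^6X}(\iota(t)^{-1}\varphi_1,\iota(t)^{-1}\varphi_2;\phi).
\end{equation}

Let $\mathcal D$ be the space of Schwartz functions $\phi$ whose Fourier transform in $(z,z')$ is supported in a fixed compact subset of $(\R^\times)^4$. We will enlarge this compact set a bounded number of times.

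\subsection{Estimation of the period}

\begin{lemma}\label{upper}
Assume $\cH(\sigma)$. If $\phi\in\mathcal D$ and $X^{\pm1},\beta^{\pm1},T\leq L$, then
$$C_X(\varphi_1,\varphi_2;\phi)\ll L^\eps\cS(\varphi_1)\cS(\varphi_2)\cS(\phi)\Big(\frac1{T^2}+\frac{X^{\sigma-1}}T\Big),$$
where the order of the norms depends on $\eps$.
\end{lemma}

\begin{proof}
We suppress the norms. By a Fourier expansion we may assume that $\phi=\psi_1\otimes\overline{\psi_2}$ with $\tilde\psi_i\in C_c^\infty((\R^\times)^2)$, and we apply Lemma \ref{period}.

Let $(\varphi,\psi^\beta)$ be either of the two pairs. Write $s=\diag(1/y,y)\mathsf k$ with $\mathsf k\in{\rm SO}(2)$, and put $Y=Xy^2$. Then
$$w^s(q,r,n)=\frac Y{y^3|n|}\,\tilde\psi_{\mathsf k}\Big(\frac q{\sqrt{\beta Y}},\frac{r\sqrt\beta}{\sqrt Y}\Big)\,\mathcal W_{\iota(\mathsf k)\varphi}\Big(\diag\Big(\frac{yn}Y,\frac nY,1\Big)\Big).$$
By \eqref{whit}, this function is
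\begin{equation}\label{wbound}
\ll y^{-5/2}\Big(\frac Y{|n|}\Big)^{1/2}\Big(1+y+\frac{|n|}Y+\frac{|q|}{\sqrt{\beta Y}}+\frac{|r|\sqrt\beta}{\sqrt Y}\Big)^{-B},
\end{equation}
and the same holds after any number of applications of $q\partial_q$, $r\partial_r$, $n\partial_n$, $y\partial_y$. Up to an error $O(L^{-B})$ we may therefore assume $y\leq L^\eps$ and $Y\geq L^{-\eps}$. We claim that then
\begin{equation}\label{claim}
\|w^s\|_H^2\ll L^\eps y^{-5}Y(H+Y^\sigma)\qquad(H>0).
\end{equation}

For the terms with $qr\neq0$ this follows from a smooth dyadic partition in $q,r,n$, together with \eqref{wbound} and $\cH(\sigma)$. For the terms with $qr=0$ we note that $\int\tilde\psi_{\mathsf k}(q,0)\,dq=\int\psi=0$ and $\int\tilde\psi_{\mathsf k}(0,r)\,dr=\psi(0)=0$. Comparing sums with integrals, we get $\sum_{qr=0}\tilde\psi_{\mathsf k}(aq,br)\ll1$ uniformly in $a,b>0$. A line contains at most one point $(0,n)$, and then $|h_\fl|=\nu|n|$. Since $\omega_\fl/\nu=d_1$, these terms contribute
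$$\ll y^{-5}Y\sum_{d_1,d_2}d_1\sum_{m^2|n|\leq H/(d_1d_2)^3}|A(n,m)|^2\ll y^{-5}YH$$
by \eqref{RS}. This proves \eqref{claim}.

Next we show that only small shifts matter. Write $s\nn(T)=\nn(\theta)s'$ with $s'=\diag(1/y',y')\mathsf k'$. By \eqref{phase}, the integrand in Lemma \ref{period} is
$$\Sigma_\fl(w_1^s)\overline{\Sigma_\fl(w_2^{s'})}e(\theta h_\fl/X).$$
Taking Hilbert--Schmidt norms in $\nn(T)=s^{-1}\nn(\theta)s'$ gives
$$(\theta yy')^2+(y/y'-y'/y)^2=T^2.$$
The quantities $y'/y$, $\mathsf k'$ and $\theta y^2$ depend only on $\mathsf k$. We localize $y$ and $y'$ smoothly in dyadic ranges and distinguish two cases according to $\mathsf k$.

If $\max(y/y',y'/y)\leq T/2$, then $|\theta|\geq T/(2yy')$, and we integrate by parts repeatedly in $y$. Otherwise $\min(y,y')^2\leq2yy'/T$, while \eqref{wbound} restricts us to $|h_\fl|\leq L^\eps X\min(y,y')^2$. In both cases the lines with
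$$|h_\fl|>H:=L^\eps Xyy'/T$$
contribute $O(L^{-B})$.

For this $H$, \eqref{claim} and $2\sigma\geq1$ give $\|w_1^s\|_H^2\ll L^\eps y^{-2}X(X/T+X^\sigma)$, and similarly for $w_2^{s'}$. The set of bottom rows $\xi$ with $|\xi|\ll y$ and $|\xi\nn(T)|\ll y'$ has area $O(yy'/T)$. By the Cauchy--Schwarz inequality, each dyadic range contributes
$$\ll\frac{L^\eps}{X^2}\cdot\frac{yy'}T\cdot\frac X{yy'}\Big(\frac XT+X^\sigma\Big),$$
and the lemma follows.
\end{proof}

\subsection{From the mean square to the period}\label{extract}
Fix $w=w_1(q,r)w_2(n)$. Until Proposition \ref{main} is proved, implied constants may depend on $w$. Let $QR=X$ be large and put $\beta=Q/R$. By symmetry in $q$ and $r$ we may assume $X^{-1}\ll\beta\leq1$. Choose $\varphi,\psi$ as in the proof of Lemma \ref{trivial}, and put $\phi=\psi\otimes\bar\psi\in\mathcal D$. The weight $w^s$ attached to $(\varphi,\psi^\beta)$ equals $w_{Q,R,X}$ at $s=I_2$.

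Let $P=X^\delta$ for a small $\delta>0$. In expressions such as $P^{O(1)}$, the exponent may depend on $\eps$ but never on $\delta$. We call a number \emph{negligible} if it is $O(X^{-B})$, and a function negligible if it is $O(X^{-B}(1+|\cdot|)^{-B})$, with $B$ as large as we wish.

With Theorem \ref{thm2} in mind, we consider a general interval $I=[h_0-H,h_0+H]$ with $X^{2/3}\leq H\leq X$ and $|h_0|\leq X$. We majorize its characteristic function by $\hat\Omega((h-h_0)/H)$, for a fixed even $\Omega\in C_c^\infty(\R)$ with $\hat\Omega\geq0$. Then
$$\|w_{Q,R,X}\|_I^2\leq\frac HX\int_\R\Omega\Big(\frac{TH}X\Big)\sum_\fl\omega_\fl|\Sigma_\fl(w_{Q,R,X})|^2e\Big(\frac{(h_\fl-h_0)T}X\Big)dT.$$
We use Lemma \ref{trivial} for $|T|\ll P^{30}$ and split the rest smoothly into dyadic ranges. Negative $T$ give complex conjugates. Thus
\begin{equation}\label{window}
\|w_{Q,R,X}\|_I^2\ll P^{O(1)}XH\Big(1+\max_{P^{30}\leq T_1\ll X/H}T_1|\cB(T_1)|\Big),
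\end{equation}
where
$$\cB(T_1)=\frac1{X^2}\int\Omega_1\Big(\frac T{T_1}\Big)\sum_\fl\omega_\fl|\Sigma_\fl(w_{Q,R,X})|^2e\Big(\frac{(h_\fl-h_0)T}X\Big)\frac{dT}{T_1}$$
for a smooth $\Omega_1$ supported in $[1,4]$ with bounded derivatives.

For $y,y'\neq0$ put $\xi=(y'-y)/T$, $s=\left(\begin{smallmatrix}1/y&0\\\xi&y\end{smallmatrix}\right)$ and $s'=\left(\begin{smallmatrix}1/y'&0\\\xi&y'\end{smallmatrix}\right)$. Then $s\nn(T)=\nn(T/yy')s'$. Define
$$J_T(y,y')=\frac1{X^2}\sum_\fl\omega_\fl\Sigma_\fl(w^s)\overline{\Sigma_\fl(w^{s'})}e\Big(\frac{h_\fl T}{Xyy'}\Big).$$
By Lemma \ref{period}, \eqref{equiv} and \eqref{phase}, we have $\|J_T\|_1\ll X^{O(1)}$ and
\begin{equation}\label{JT}
\iint_{\R^2}J_T(y,y')e(py-p'y')\,dy\,dy'=T\,C_X(u_p\varphi,u_{p'}\varphi;\phi).
\end{equation}

Now $\cB(T_1)$ is the value at $y=y'=1$ of
$$\int\Omega_1\Big(\frac T{T_1yy'}\Big)e\Big(\frac{-h_0T}{Xyy'}\Big)J_T(y,y')\frac{dT}{T_1yy'}.$$
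After the substitution $T\mapsto Tyy'$, the exponentials no longer depend on $y,y'$. Hence all derivatives of this function on $[1/2,2]^2$ are $O(X^{O(1)})$, with an exponent independent of their order. We multiply by a cutoff and apply Fourier inversion at $(1,1)$. Frequencies larger than $P$ are negligible. Taking the $T$-integral outside and using \eqref{JT}, we obtain, up to a negligible error,
\begin{equation}\label{Bbound}
\cB(T_1)\ll P^2\sup_{T\asymp T_1}\sup_g\ T\,\Big|\iint\hat g(p,p')C_X(u_p\varphi,u_{p'}\varphi;\phi)\,dp\,dp'\Big|.
\end{equation}
Here
\begin{equation}\label{g}
g(y,y')=g_0(y,y')e\Big(\frac{-h_0T}{Xyy'}\Big)=\iint\hat g(p,p')e(py-p'y')\,dp\,dp',
\end{equation}
where $g_0$ is supported in $[1/2,2]^2$ and $\partial^jg_0\ll_jP^{|j|}$. We put $U=|h_0|T/X$.

\subsection{The reciprocity formula}
We keep $X$, $\beta$, $T$ and the fixed function $\phi\in\mathcal D$. Put
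$$\Lambda_\bx=\begin{pmatrix}q+z/T&-z/T\\z'/T&q'-z'/T\end{pmatrix},\qquad\Delta(\bx)=\det\Lambda_\bx=qq'+\frac{q'z-qz'}T.$$
To a column $\bb=(b_1,b_2)^\top$ we attach $c_2=(b_1-b_2)/T$ and the columns $\bc=(b_1,c_2)^\top$, $\bc'=(b_2,c_2)^\top$. Direct computation gives
\begin{equation}\label{algebra}
\begin{gathered}
\bar u(\bc)\iota(\nn(T))=\iota(\nn(T))\bar u(\bc'),\\
\det M=-\beta T\Delta(\langle M\rangle),\qquad M\bc=\beta^{1/2}\Lambda_{\langle M\rangle}\bb.
\end{gathered}
\end{equation}
Let $\chi\in C_c^\infty((0,\infty))$ equal $1$ on a neighbourhood of the values that $|qq'|$ takes on the support of $\phi$. Put $\phi^\circ=\chi(|\Delta|)\phi$. The function $\phi-\phi^\circ$ is supported on $|z|+|z'|\gg T$, so it is negligible.

Let $P\leq V\leq T/P^3$. Let $\alpha(t,\bb)$ be smooth, supported in $1\leq t\leq2$, $|\bb|\ll1/V$, and such that
\begin{equation}\label{alpha}
\partial_t^i\partial_\bb^j\alpha\ll_{i,j}V^{4+i+2|j|}.
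\end{equation}
For $\varphi_1,\varphi_2\in\pi$, each of whose Sobolev norms is bounded by a power of $X$, put
$$C(\alpha;\varphi_1,\varphi_2)=\iint\alpha(t,\bb)\,C_{t^6X}(\bar u(\bc)\varphi_1,\bar u(\bc')\varphi_2;\phi)\,d\bb\,dt.$$

\begin{lemma}\label{recip}
Put $X^*=T^6/X$. Up to a negligible error,
$$C(\alpha;\varphi_1,\varphi_2)=\frac{T^3}X\int_{t\asymp1}\int_{|\bb|\ll V^2P}C_{t^6X^*}(\bar u(\bc)\varphi_1^\vee,\bar u(\bc')\varphi_2^\vee;\phi^*_{t,\bb})\,t^5\,d\bb\,dt$$
for certain Schwartz functions $\phi^*_{t,\bb}$ with the following properties.

{\rm (a)} If $V^4\leq T$, then $\phi^*_{t,\bb}$ is the sum of a negligible function and an element of $\mathcal D$ whose Schwartz norms of order $B$ are $O(V^{O(B)})$.

{\rm (b)} With norms in $L^2(\Gamma_2\backslash G_2)$, we have $\iint\|\cE_{\phi^*_{t,\bb}}\|^2\,t^5\,d\bb\,dt\ll\|\alpha\|_2^2\,\|\cE_{\phi^\circ}\|^2$.
\end{lemma}

\begin{proof}
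\emph{Step 1: coordinates.} Let $\Phi_\varkappa(\by,\bx)$ be a smooth family of Schwartz functions on $\R^2\times\R^4$, supported in $\varkappa\asymp1$. For $\rho>0$ consider the family
\begin{equation}\label{fk}
f_k(\mathbf z,Z')=\frac1\beta\Phi_{k/\beta T}\Big(\frac{\mathbf z}{\rho\sqrt\beta},\frac{\langle Z'\rangle}\rho\Big).
\end{equation}
Almost every point of $\mathfrak X$ is uniquely of the form $Z=t\rho(s\bc,s)$ with $t>0$, $s\in\Gamma_2\backslash G_2$, $\bb\in\R^2$. In these coordinates $dZ=c_0\rho^6T^{-1}t^5\,dt\,ds\,d\bb$ for an absolute constant $c_0>0$, and $g_Z=\iota(t\rho s)\bar u(\bc)$. By \eqref{algebra},
\begin{equation}\label{slice}
\cF(Z)=\cE_{\phi_{t,\bb}}(s),\qquad\phi_{t,\bb}(\bx):=\Phi_{|\Delta(\bx)|}(t\Lambda_\bx\bb,t\bx),
\end{equation}
and hence
\begin{equation}\label{disint}
\int_{\mathfrak X}\Psi^\flat\cF=\frac{c_0\rho^6}T\iint C_{t^6\rho^6}(\bar u(\bc)\varphi_1,\bar u(\bc')\varphi_2;\phi_{t,\bb})\,t^5\,d\bb\,dt.
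\end{equation}

Let $\hat\Phi_\varkappa$ be the Fourier transform in $\by$ combined with the symplectic Fourier transforms in $(q,z)$ and $(q',z')$. Put $\Phi^*_\varkappa(\by,\bx)=\varkappa^{-3}\hat\Phi_\varkappa(\by/\varkappa,\bx/\varkappa)$. Since $\nn(T)$ preserves the symplectic form, a change of variables shows that
\begin{equation}\label{dualfamily}
f_k^*(\mathbf z,Z')=\frac{\rho^6}{T^3}\cdot\frac1\beta\Phi^*_{k/\beta T}\Big(\frac{\mathbf z}{\rho^*\sqrt\beta},\frac{\langle Z'\rangle}{\rho^*}\Big),\qquad\rho^*=\frac T\rho.
\end{equation}
Apart from the first factor, this is again of the form \eqref{fk}. Let $\phi^*_{t,\bb}$ be obtained from $\Phi^*$ as in \eqref{slice}.

We now take $\rho=X^{1/6}$ and
$$\Phi_\varkappa(\by,\bx)=\chi(\varkappa)\,t^{-5}\alpha(t,\Lambda_\bx^{-1}\by)\,\phi(\bx/t),\qquad\text{where }t=(|\Delta(\bx)|/\varkappa)^{1/2}.$$
Then $\phi_{t,\bb}=t^{-5}\alpha(t,\bb)\phi^\circ$. By \eqref{crude}, the integral \eqref{disint} equals $c_0XT^{-1}C(\alpha;\varphi_1,\varphi_2)$ up to a negligible error. Since $\Phi_\varkappa$ vanishes where $\Delta=0$, we have $\mathcal R(\Psi,\mathbf f)=0$.

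\emph{Step 2: localization of $\Phi^*$.} The quantities $\Lambda_\bx$ and $\Delta(\bx)$ depend on $z,z'$ only through $\zeta=(z/T,z'/T)$. We treat $\zeta$ in these two quantities as an independent variable. Let $\Phi^0_\varkappa$ be the Taylor polynomial of $\Phi_\varkappa$ about $\zeta=0$, of large degree depending on $\delta$, evaluated at $\zeta=(z/T,z'/T)$.

By \eqref{alpha} and $|\bb|\ll1/V$, each $\zeta$-derivative costs $O(V)$, up to powers of $1+|\bx|$ which the decay of $\phi$ absorbs. As $V/T\leq P^{-3}$, the remainder is negligible together with as many derivatives as we wish. Its Fourier transform is therefore negligible too.

For fixed $\varkappa,\by,q,q'$, the function $\Phi^0_\varkappa$ is a combination, with coefficients polynomial in $z,z'$, of derivatives of $\phi$ at $\bx/t_0$, where $t_0=(|qq'|/\varkappa)^{1/2}\in[1,2]$. Hence its Fourier transform in $(z,z')$, with dual variables $(r,r')$, is supported in
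$$\varkappa\asymp1,\qquad|\by|\ll1/V,\qquad|q|,|r|,|q'|,|r'|\asymp1.$$
It has size $O(V^4)$. Each derivative costs $O(V)$ in $\varkappa,q,q'$, $O(V^2)$ in $\by$, and $O(1)$ in $r,r'$.

In these variables the symplectic Fourier transform simply exchanges $q$ with $r$ and $q'$ with $r'$. So the function $\Phi^{0*}_\varkappa(\by,\cdot)$ obtained from $\Phi^0$ lies in $\mathcal D$, and
\begin{equation}\label{dualbound}
\Phi^{0*}_\varkappa(\by,\bx)\ll V^2\Big(1+\frac{|\by|}{V^2}+\frac{|z|+|z'|}V\Big)^{-B}.
\end{equation}
In \eqref{dualbound}, each derivative costs $O(V)$ in $\varkappa$, $O(1/V)$ in $\by$, and $O(1)$ in $\bx$.

Thus $\Phi^*_\varkappa$ is negligible outside the region
$$|q|,|q'|\asymp1,\qquad|z|,|z'|\leq VP,\qquad|\by|\leq V^2P.$$
On this region $|\Delta(\bx)|\asymp1$ and $\Lambda_\bx^{-1}$ is bounded, because $VP\leq T/P^2$. In particular $f_k^*$ is negligible on matrices of rank at most one, so $\mathcal R(\Psi^\vee,\mathbf f^*)$ is negligible by \eqref{decay}. For the same reason, and by \eqref{flatbound}, we may restrict $\int_{\mathfrak X}(\Psi^\vee)^\flat\cF^*$ to $t\asymp1$, $|\bb|\ll V^2P$ at a negligible cost.

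\emph{Step 3: conclusion.} The stated identity follows from Lemma \ref{poisson}, \eqref{disint} and \eqref{dualfamily}, since
$$\frac TX\cdot\frac X{T^3}\cdot\frac{X^*}T=\frac{T^3}X.$$
Part (b) follows from $\|\cF\|=\|\cF^*\|$ and \eqref{slice}, since $(X/T^3)^2X^*=X$.

For (a) we may replace $\Phi^*$ with $\Phi^{0*}$. We expand $\Phi^{0*}_{|\Delta(\bx)|}(t\Lambda_\bx\bb,t\bx)$ in $\zeta$ as in Step 2. By \eqref{dualbound} and $|\bb|\ll V^2P$, each $\zeta$-derivative costs $O(VP)$, and each factor $z/T$ or $z'/T$ contributes $O(V/T)$. Since $V^2P/T\leq1/P$, the remainder is negligible. The Taylor polynomial lies in $\mathcal D$ as before, and \eqref{dualbound} gives the bounds for its norms.
\end{proof}

\subsection{The endgame}
Assume $\cH(\sigma)$, and suppose that $U\leq P^2$ in \eqref{Bbound}. Then we can truncate the integral there at $|p|,|p'|\leq P^3$. Put $V=P^7$. By \eqref{scale}, for all $t$ and $\bb$,
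$$C_X(u_p\varphi,u_{p'}\varphi;\phi)=C_{t^6X}(\bar u(\bc)\varphi_1^{t,\bb},\bar u(\bc')\varphi_2^{t,\bb};\phi),$$
where $\varphi_1^{t,\bb}=\bar u(-\bc)\iota(t)^{-1}u_p\varphi$ and $\varphi_2^{t,\bb}=\bar u(-\bc')\iota(t)^{-1}u_{p'}\varphi$. We integrate this identity against $V^2\eta(t,V\bb)$, for a fixed smooth $\eta$ of integral $1$ supported in $[1,2]\times[-1,1]^2$.

After multiplication by a cutoff, we expand the $\pi$-valued functions $\varphi_i^{t,\bb}$ in Fourier series in $(t,V\bb)$. Their derivatives of order $j$ have Sobolev norms of order $B$ bounded by $O(P^{6(B+j)})$, so frequencies larger than $V$ are negligible. Thus $C_X(u_p\varphi,u_{p'}\varphi;\phi)$ is, up to a negligible error, a sum of $P^{O(1)}$ terms $C(\alpha;\varphi_1,\varphi_2)$. In each of them $\alpha$ satisfies \eqref{alpha} and $\cS(\varphi_i)\ll P^{O(B)}$.

We apply Lemma \ref{recip}(a), and then Lemma \ref{upper} for the dual form. This gives
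\begin{equation}\label{small}
T_1\cB(T_1)\ll X^\eps P^{O(1)}\frac{T_1^5}X\Big(\frac1{T_1^2}+\frac1{T_1}\Big(\frac{T_1^6}X\Big)^{\sigma-1}\Big)=X^\eps P^{O(1)}\Big(\frac{T_1^3}X+\frac{T_1^{6\sigma-2}}{X^\sigma}\Big).
\end{equation}

Now let $h_0=0$, so that $U=0$, and choose $\delta$ small in terms of $\eps$. The last parenthesis in \eqref{small} is bounded for $T_1\ll X^{\sigma/(6\sigma-2)}$, because $\sigma/(6\sigma-2)\leq1/3$. By \eqref{window},
$$\|w_{Q,R,X}\|_H^2\ll X^{1+\eps}H\qquad\text{for }X^{\sigma'}\leq H\leq X,\qquad\sigma':=\frac{5\sigma-2}{6\sigma-2}.$$
The left-hand side is non-decreasing in $H$. By Remark \ref{ubp} and Lemma \ref{trivial}, $\cH(\sigma)$ therefore implies $\cH(\sigma')$. We know $\cH(1)$, and
$$0\leq\sigma'-\frac23=\frac{\sigma-2/3}{6\sigma-2}\leq\frac12\Big(\sigma-\frac23\Big).$$
Hence $\cH(\sigma)$ holds for every $\sigma>2/3$, which is equivalent to $\cH(2/3)$. This proves Proposition \ref{main}.

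\medskip

To deduce Theorem \ref{thm1}, we divide the equation by $(\lambda_1,\lambda_2)$ and assume that $d_i=|\lambda_i|$ are coprime. We may also assume $d_i\leq2x$. We open the divisor function, localize the two divisors in $O(\log2x)$ dyadic ranges, and absorb the signs of $\lambda_1,\lambda_2$ in the variables $q,n$.

The solutions of $d_1j-d_2n=h$ form a single line $\fl$ with $m=1$ and $h_\fl=d_1^3d_2^2h$. Each dyadic piece of $S(h)$ is $\Sigma_\fl(w_{Q,R,X})$ with $QR=X=d_1^3d_2^2x$ and $w$ in a bounded family. Dropping all other lines in Proposition \ref{main}, we obtain
$$d_1^4d_2^3\sum_{|h|\leq H}|S(h)|^2\ll x^\eps X(d_1^3d_2^2H+X^{2/3}).$$
This is Theorem \ref{thm1}.

\section{Proof of Theorem \ref{thm2}}

We return to the setting of Section \ref{extract}, with $X^{4/5}\ll|h_0|\leq X/P^3$. If $U\leq P^2$, then \eqref{small} applies. For larger $U$ we will estimate the dual side of Lemma \ref{recip} in $L^2$.

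\begin{lemma}\label{L2}
We have $\|\cE_{\phi^\circ}\|^2\ll(\log T)^3$.
\end{lemma}

\begin{proof}
Only non-singular $M$ occur in $\cE_{\phi^\circ}$. Their rows are positive multiples of non-proportional primitive vectors $v,v'$. Since $\beta\leq1$, summing over the multiples gives
$$\cE_{\phi^\circ}(s)\ll\sum_{v,v'}\frac{(1+|vs|)^{-10}(1+|v's\nn(T)|)^{-10}}{|vs|\,|v's\nn(T)|}.$$
A unimodular lattice has $O(1+r^2)$ primitive vectors of length at most $r$. So the Cauchy--Schwarz inequality gives $|\cE_{\phi^\circ}(s)|^2\ll\sum_{v,v'}\Theta(|vs|)\Theta(|v's\nn(T)|)$ with $\Theta(r)=r^{-2}(1+r)^{-10}$. The pairs of determinant $k$ form at most $|k|$ orbits under $\Gamma_2$. Unfolding, we obtain
$$\|\cE_{\phi^\circ}\|^2\ll\sum_{k\neq0}\int_{\R^2}\Theta(|v'\nn(T)|)\int_{\det(v,v')=k}\Theta(|v|)\,d\ell(v)\,\frac{dv'}{|v'|},$$
where $d\ell$ is arc length.

In the range $|v|\asymp r_1$, $|v'\nn(T)|\asymp r_2$, only $1\leq|k|\ll Tr_1r_2$ occur. The arc length is $O(r_1)$, and $\int|v'|^{-1}dv'\ll r_2T^{-1}\log T$. This range therefore contributes $O((1+r_1)^{-10}(1+r_2)^{-10}\log T)$. We sum over dyadic $r_1,r_2$ with $r_1r_2\gg1/T$.
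\end{proof}

Lemma \ref{recip}(b), Lemma \ref{L2}, \eqref{flatbound} and the Cauchy--Schwarz inequality give, up to a negligible error,
\begin{equation}\label{L2bound}
C(\alpha;\varphi_1,\varphi_2)\ll P^2\frac{T^3V^2}X\|\alpha\|_2\|\varphi_1\|_\infty\|\varphi_2\|_\infty.
\end{equation}

Let $U>P^2$. Integration by parts in \eqref{g} allows us to insert a smooth cutoff to $|p|,|p'|\asymp U$ in \eqref{Bbound}. We apply \eqref{scale}, average smoothly over $t\in[1,2]$, and substitute $b_1=1/(t^3p)$, $b_2=1/(t^3p')$. With $\mathsf d=\diag(U,1/U,1)$ we have
$$\iota(t)^{-1}u_p=\bar u(\bc)\,\mathsf d\,\gamma_1,\qquad\iota(t)^{-1}u_{p'}=\bar u(\bc')\,\mathsf d\,\gamma_2,$$
where
$$\gamma_i=\begin{pmatrix}1/U&1/(Ub_i)&0\\-Ub_i&0&0\\-c_2&-c_2/b_i&1\end{pmatrix}\iota(t)^{-1}.$$

For $|b_1|,|b_2|\asymp1/U$, the matrices $\gamma_i$ are bounded, and so are all their derivatives in $(t,U\bb)$. We expand $\gamma_i\varphi$ in Fourier series in these variables and truncate at frequency $P$. The double integral in \eqref{Bbound} becomes a sum of $P^{O(1)}$ terms $C(\alpha;\varphi_1,\varphi_2)$. Here $\varphi_i$ is the translate by $\mathsf d$ of a Fourier coefficient, so that $\|\varphi_i\|_\infty\ll1$. The weight is
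$$\alpha(t,\bb)=\frac1{t^6b_1^2b_2^2}\,\hat g\Big(\frac1{t^3b_1},\frac1{t^3b_2}\Big)\eta(t,U\bb),$$
where $\eta$ is supported in a fixed compact subset of $[1,2]\times(\R^\times)^2$ and $\partial^j\eta\ll P^{|j|}$.

The function $\hat g$ and all its derivatives are bounded, so \eqref{alpha} holds with $V=U\leq T/P^3$. By Plancherel's theorem, $\|\alpha\|_2\ll U^2\|g\|_2\ll U^2$. Hence \eqref{Bbound} and \eqref{L2bound} give
$$T_1\cB(T_1)\ll P^{O(1)}\frac{T_1^5}X\Big(\frac{|h_0|T_1}X\Big)^4.$$
We insert this and \eqref{small} with $\sigma=1$ in \eqref{window}, and obtain
$$\|w_{Q,R,X}\|_I^2\ll X^{1+\eps}P^{O(1)}H\Big(1+\frac{X^3}{H^4}+\frac{X^4h_0^4}{H^9}\Big).$$
For $H=(X|h_0|)^{4/9}\gg X^{4/5}$ the parenthesis is bounded. We choose $\delta$ small in terms of $\eps$ and keep only the line with $m=1$ and $h_\fl=h_0=d_1^3d_2^2h$, as at the end of the previous section. This gives $|S(h)|^2\ll x^{13/9+\eps}|h|^{4/9}$. The second statement of Theorem \ref{thm2} follows on using Theorem \ref{thm1} for $|h|\leq x^{4/5}$.

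\section{Proof of Theorem \ref{thm3}}

We follow the divisor switching in \cite[Section 5]{BL}, but make use of the average over $d_1,d_2$ in Proposition \ref{main}. Let $N=Q^{12/5}$, and let $V$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For even primitive $\chi$ modulo $q$, with Gauss sum $\tau(\chi)$, the functional equation gives
$$L(1/2,F\times\chi)=\sum_n\frac{A(n,1)\chi(n)}{\sqrt n}V\Big(\frac nN\Big)+\frac{\tau(\chi)^3}{q^{3/2}}\sum_n\frac{\overline{A(n,1)\chi(n)}}{\sqrt n}V^*\Big(\frac{nN}{q^3}\Big),$$
where $V^*(y)\ll y^{-\eps}(1+y)^{-B}$ does not depend on $\chi$. By the bound for hyper-Kloosterman sums, $q^{-3/2}\sum_\chi\tau(\chi)^3\bar\chi(n)\ll q^{1/2+\eps}$; see \cite[Section 5]{BL}. The second sum therefore contributes $O(Q^{3+\eps}N^{-1/2})=O(Q^{9/5+\eps})$.

By orthogonality, the first sum contributes
$$\frac12\sum_\pm\sum_{a,d,f}\mu(a)\mu(f)\,d\,W\Big(\frac{adf}Q\Big)\sum_{\substack{n\equiv\pm1\ ({\rm mod}\ ad)\\(n,f)=1}}\frac{A(n,1)}{\sqrt n}V\Big(\frac nN\Big).$$
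The term $n=1$ with the sign $+$ has generating series $\frac12\zeta(s-1)/\zeta(s)^2$. It gives the main term with error $O(Q^{1+\eps})$. In all other terms we write $n\mp1=adr$ with $r\geq1$.

Let $A^*$ be the Dirichlet inverse of $A(\cdot,1)$. It is supported on the numbers $b=b_1b_2^2b_3^3$ with $b_1b_2b_3$ squarefree, where $|A^*(b)|=|A(b_1b_2,1)|$. Comparing Euler products, we find
$$\mathbf 1_{(n,f)=1}A(n,1)=\sum_{\substack{bn'=n\\b_1b_2b_3\mid f}}A^*(b)A(n',1).$$
We write $f=b_1b_2b_3f_0$ and fix $f_0\ll Q$. We localize $bn'\asymp x\ll N$ smoothly, and restrict to dyadic ranges $a\asymp D_1$, $b_i\asymp B_i$. Put $B_0=B_1B_2B_3$ and $D_2=B_1B_2^2B_3^3\leq B_0^3$. Such a piece is
\begin{equation}\label{piece}
\ll\frac Q{f_0D_1B_0\sqrt x}\sum_{a,b}|A^*(b)|\,|S_{a,b}|,
\end{equation}
where $S_{a,b}$ is a sum of $A(n',1)$ over the solutions of $a\,dr-bn'=\mp1$, with a smooth dyadic weight in $d,r,n'$. It vanishes unless $(a,b)=1$.

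If $D_1D_2\geq x^{1/6}$, we estimate trivially. By the divisor bound and \eqref{RS}, the double sum is $O(Q^\eps B_0x/D_2)$. Hence \eqref{piece} is $O(Q^{1+\eps}x^{1/3}/f_0)$.

If $D_1D_2<x^{1/6}$, we apply Proposition \ref{main} and Remark \ref{ubp} with $X=D_1^3D_2^2x$ and $H\asymp D_1^3D_2^2\leq X^{2/3}$. Keeping the lines with $(m,d_1,d_2)=(1,a,b)$, we get
$$\sum_{a,b}|S_{a,b}|^2\ll Q^\eps D_1D_2^{1/3}x^{5/3}.$$
Also $\sum_{a,b}|A^*(b)|^2\ll Q^\eps D_1B_0$. By the Cauchy--Schwarz inequality, \eqref{piece} is
$$\ll\frac{Q^{1+\eps}x^{1/3}}{f_0}\cdot\frac{D_2^{1/6}}{B_0^{1/2}}\leq\frac{Q^{1+\eps}x^{1/3}}{f_0}.$$

Summing over $f_0$ and the dyadic ranges gives $O(Q^{1+\eps}N^{1/3})=O(Q^{9/5+\eps})$. This proves Theorem \ref{thm3}.

\begin{thebibliography}{MM}
\bibitem[BH]{BH} V. Blomer and G. Harcos, \emph{The spectral decomposition of shifted convolution sums}, Duke Math. J. 144 (2008).
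\bibitem[BL]{BL} V. Blomer and J. Li, \emph{A higher rank shifted convolution problem with applications to $L$-functions}, arXiv preprint, November 2025.
\bibitem[De]{De} J.-M. Deshouillers, \emph{Majorations en moyenne de sommes de Kloosterman}, S\'em. Th\'eor. Nombres Bordeaux (1981/82).
\bibitem[DI]{DI} J.-M. Deshouillers and H. Iwaniec, \emph{Kloosterman sums and Fourier coefficients of cusp forms}, Invent. Math. 70 (1982).
\bibitem[Go]{Go} D. Goldfeld, \emph{Automorphic forms and $L$-functions for the group ${\rm GL}(n,\R)$}, Cambridge University Press, 2006.
\bibitem[HB]{HB} D. R. Heath-Brown, \emph{A mean value estimate for real character sums}, Acta Arith. 72 (1995).
\bibitem[Ho]{Ho} C. Hooley, \emph{An asymptotic formula in the theory of numbers}, Proc. London Math. Soc. 7 (1957).
\bibitem[HL]{HL} G. Hu and G. L\"u, \emph{New bounds for ${\rm GL}(3)\times{\rm GL}(2)$ shifted convolution sums}, arXiv:2610.20182.
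\bibitem[JS]{JS} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations I}, Amer. J. Math. 103 (1981).
\bibitem[Ko]{Ko} M. Koecher, \emph{\"Uber Dirichlet-Reihen mit Funktionalgleichung}, J. Reine Angew. Math. 192 (1953).
\bibitem[MS]{MS} S. D. Miller and W. Schmid, \emph{On the rapid decay of cuspidal automorphic forms}, Adv. Math. 231 (2012).
\bibitem[Mu]{Mu} R. Munshi, \emph{Shifted convolution sums for ${\rm GL}(3)\times{\rm GL}(2)$}, Duke Math. J. 162 (2013).
\bibitem[Pi]{Pi} N. Pitt, \emph{On shifted convolutions of $\zeta^3(s)$ with automorphic $L$-functions}, Duke Math. J. 77 (1995).
\bibitem[Si]{Si} C. L. Siegel, \emph{A mean value theorem in geometry of numbers}, Ann. of Math. 46 (1945).
\bibitem[Ta]{Ta} H. Tang, \emph{A shifted convolution sum of $d_3$ and the Fourier coefficients of Hecke--Maass forms II}, Bull. Aust. Math. Soc. 101 (2020).
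\bibitem[To]{To} B. Topacogullari, \emph{The shifted convolution of divisor functions}, Q. J. Math. 67 (2016).
\bibitem[Ve]{Ve} A. Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. 172 (2010).
\bibitem[Wa]{Wa} N. Wallach, \emph{Real reductive groups II}, Academic Press, 1992.
\bibitem[Xi]{Xi} P. Xi, \emph{A shifted convolution sum for ${\rm GL}(3)\times{\rm GL}(2)$}, Forum Math. 30 (2018).
\end{thebibliography}

\end{document}
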